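\documentclass[a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Spec}{\operatorname{Spec}}
\newenvironment{proof}{\par\noindent{\bf Proof.} }{\hfill$\square$\par\medskip}
\begin{document}
\title{{\bf PLURICANONICAL SYSTEMS OF VARIETIES OF GENERAL TYPE IN POSITIVE CHARACTERISTIC}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that there are integers $\nu_n$ and $p_n$, depending only on $n$, such that $|\ell K_X|$ is birational for every $\ell\geq\nu_n$ and every $n$-fold $X$ of general type in characteristic $p>p_n$. For threefolds we obtain one bound valid in all characteristics. For the finitely many remaining primes in each higher dimension, the bound follows from resolution of singularities. In large characteristic the least canonical volume is the same as over $\mathbb C$. MSC: 14E05, 14G17, 14J40.
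\end{abstract}
\tableofcontents

\section{Introduction}

Let $X$ be a normal projective variety over an algebraically closed field. We call $X$ a variety {\bf of general type} if it has canonical singularities and $K_X$ is big. Canonical means that $K_X$ is $\mathbb Q$-Cartier and that every prime divisor on every normal birational model has nonnegative discrepancy. In particular smooth varieties are allowed.

Over $\mathbb C$, Tsuji \cite{Ts}, Hacon--McKernan \cite{HM} and Takayama \cite{Ta} proved that $|\ell K_X|$ is birational as soon as $\ell$ exceeds a constant depending only on $\dim X$. Their work leaves the following question.

\medskip\noindent{\bf Problem.} Does such a constant exist in positive characteristic? $\square$\medskip

For surfaces the answer is yes: Ekedahl \cite{Ek} extended Bombieri's theorem on $|5K_X|$ to characteristic $p$. In higher dimension only special classes have been treated. Y.~Zhang \cite{ZY} dealt with varieties whose Albanese map is separable and generically finite. L.~Zhang \cite{ZL} proved that $|\ell K_X|$ is birational for $\ell\geq43$ on minimal terminal threefolds which are irregular or Gorenstein. To our knowledge the problem was open for smooth threefolds in every positive characteristic.

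We solve it in every dimension, apart from finitely many primes.

\begin{theorem}\label{main}
For every $n$ there are integers $\nu_n$ and $p_n$ with the following property. If $X$ is an $n$-fold of general type over an algebraically closed field of characteristic $p>p_n$, then $|\ell K_X|$ defines a birational map onto its image for every $\ell\geq\nu_n$. $\square$
\end{theorem}

Both constants are independent of the volume and of the singularities of $X$. The proof uses neither minimal models nor resolution of singularities in characteristic $p$. For the other primes, consider the following statement.

\medskip\noindent{\bf Res$(n,p)$.} If $\KK$ is a field of characteristic $p$ with $[\KK:\KK^p]<\infty$, then every finitely generated extension of $\KK$ of transcendence degree at most $n$ is the function field of a regular projective $\KK$-scheme.\medskip

It holds for $n\leq3$ and all $p$, by Lipman \cite{Li} and Cossart--Piltant \cite{CP}.

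\begin{theorem}\label{three}
There is an integer $\nu$ such that $|\ell K_X|$ is birational for every $\ell\geq\nu$ and every threefold $X$ of general type, in every characteristic. More generally, if {\rm Res}$(n,p)$ holds, then a bound depending only on $n$ and $p$ exists for $n$-folds of general type in characteristic $p$. $\square$
\end{theorem}

Thus the only cases of the problem which we do not settle unconditionally are $n\geq4$, $p\leq p_n$. We have not computed the constants.

Put $\vol(X)=\limsup_\ell n!\,h^0(X,\ell K_X)/\ell^n$. Theorem \ref{main} gives $\vol(X)\geq\nu_n^{-n}$, and for large $p$ the optimal bound can be identified.

\begin{theorem}\label{volume}
Fix $n$ and $v>0$. For all sufficiently large $p$, the volumes $\leq v$ of $n$-folds of general type in characteristic $p$ form a finite set, which is the same as over $\mathbb C$. In particular, for large $p$ the least volume equals the least volume over $\mathbb C$. $\square$
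\end{theorem}

For example, the inequality $\vol(X)\geq1/1680$ of Chen--Chen \cite{CC} holds for threefolds in large characteristic.

The complex proof has three steps \cite[Section 3]{Ts}. One constructs subvarieties through a general point as log canonical centres, compares their canonical volumes with $K_X$ by subadjunction, and finishes in a bounded family. Each step meets an obstacle in characteristic $p$. Nadel's vanishing theorem fails. A variety of general type can be covered by rational curves, so the centres need not be of general type. Plurigenera are not deformation invariant. We keep the three steps and replace the tools.

\begin{enumerate}
\item We use the base loci of sections with high multiplicity at the generic point. We differentiate with respect to the point, as in Ein--K\"uchle--Lazarsfeld \cite{EKL}, and also along $X$, with poles controlled by $K_X$ as in Demailly \cite{De}. The two together make generic smoothness unnecessary. A gap in the dimensions of the base loci gives a fibration whose generic fibre has bounded degree. In characteristic zero such gap arguments go back to Nakamaye \cite{Nm}, Hwang--Keum \cite{HK} and Ambro--Ito \cite{AI}.
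\item We keep the generic fibre over its imperfect ground field, where it is still of general type. For it we prove an analogue of the subadjunction inequality of \cite[Lemma 3.10]{Ts} and \cite{Ta}. The proof combines $F$-adjunction \cite{Sc} with the induction of Siu \cite{Si} and P\u aun \cite{Pa}.
\item We replace deformation invariance by a pigeonhole argument on numerical classes.
\end{enumerate}

Our use of the Frobenius trace to produce sections follows Keeler \cite{Ke}, Musta\c t\u a \cite{Mu} and Musta\c t\u a--Schwede \cite{MS}. Hasse derivatives at the generic diagonal point also occur in recent work on Fano threefolds \cite{Ji}.

Section 2 prepares the tools. Theorems \ref{main} and \ref{three} are proved together in Section 3. Section 4 treats varieties of bounded volume and proves Theorem \ref{volume}.

\section{Preliminaries}

In Sections 2 and 3, $k$ is algebraically closed of characteristic $p>0$, and $q=p^e$ is a power of $p$. We let $X$ be an $n$-fold of general type over $k$, with function field $\LL$. For subspaces $U,U'$ of $\LL$, the span of the products is written $UU'$, and $U^\ell$ is the $\ell$-fold product. For an ideal $\mathfrak c$, the ideal generated by the $q$-th powers of its elements is $\mathfrak c^{[q]}$.

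\subsection{Pluricanonical forms and the Frobenius trace}

Let $m_0$ be the least positive integer for which there are $s_0,\dots,s_n\in H^0(X,m_0K_X)$ such that the $z_i=s_i/s_0$ form a separating transcendence basis of $\LL/k$. Using $dz=dz_1\wedge\dots\wedge dz_n$, we regard
\[
R_a=H^0(X,aK_X)=\{f\in\LL : f\,(dz)^a \text{ is regular on the smooth locus of } X\}
\]
as a subspace of $\LL$.

Every $f\in\LL$ has a unique expansion $f=\sum f_\beta^q z^\beta$ with $0\leq\beta_i<q$. Put $T_q(f)=f_{(q-1,\dots,q-1)}$. Then $f_\beta=T_q(z^{q-1-\beta}f)$. The map $f\,dz\mapsto T_q(f)\,dz$ is the iterated Cartier operator, so it is independent of the coordinates. Computing in local coordinates at smooth points, we get
\begin{equation}\label{trace}
T_q(R_{q\ell+1})\subset R_{\ell+1}.
\end{equation}
Every additive map $\psi:\LL\to\LL$ which is $q^{-1}$-linear, meaning $\psi(f^qf')=f\psi(f')$, has the form $T_q(g\,\cdot\,)$ with $g\in\LL$.

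\begin{lemma}\label{bir}
Put $m=(n+1)m_0+2$. Then $|\ell K_X|$ is birational for every $\ell\geq m$.
\end{lemma}
\begin{proof}
Let $\ell\geq nm_0+2$ and $a=q(\ell-1-nm_0)+1$. For large $q$ the system $R_a$ is birational. If $f\in R_a$, then $s_0^{nq}z^{q-1-\beta}f\in R_{q(\ell-1)+1}$. By (\ref{trace}),
\[
s_0^{nq}f=\sum g_\beta^qz^\beta,\qquad g_\beta\in R_\ell .
\]
In particular $R_\ell\neq0$. If $\ell\geq m$, then $R_\ell\supset R_{m_0}R_{\ell-m_0}$, so the field generated by the ratios of elements of $R_\ell$ contains the $z_i$. By the expansion above it contains all ratios of elements of $R_a$. Hence it is $\LL$.
\end{proof}

It therefore suffices to bound $m$. We multiply the $s_i$ by a common factor so that $s_i\in R_m$. We choose $s_{n+1}\in R_m$ such that $z_{n+1}=s_{n+1}/s_0$ generates $\LL$ over $k(z_1,\dots,z_n)$. Put
\[
S_a=R_{am},\qquad c=2n+3 .
\]
Two facts will be used repeatedly. First, $R_j\neq0$ for $j\geq m$, so we can {\bf raise the degree} of a section by any $j\geq m$, multiplying it by a nonzero element of $\LL$. Second, any finite subset of $\LL$ is carried into some $S_a$ by multiplication by a nonzero element of $\LL$.

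\subsection{Differentiation of pluricanonical forms}

Let $D^\alpha$ be the Hasse derivatives of $\LL$ with respect to $z_1,\dots,z_n$.

\begin{lemma}\label{deriv}
There is $\vartheta\in\LL^*$ such that, for all $a$, $\alpha$ and $s\in S_a$,
\[
\partial^\alpha s:=\vartheta^{|\alpha|}s_0^a\,D^\alpha(s/s_0^a)\in S_{a+c|\alpha|}.
\]
\end{lemma}
\begin{proof}
Let $w$ be \'etale coordinates on a smooth variety. Let $y$ be regular functions forming a separating transcendence basis, with Jacobian matrix $M=\partial y/\partial w$ and determinant $\Delta$. We claim that $\Delta^{2|\alpha|}D_y^\alpha h$ is regular whenever $h$ is regular.

Write the Taylor expansion as $y(w+\omega)=y(w)+M\omega+Q(\omega)$, with $Q$ of order at least two. With $\omega=\Delta\omega'$, the equation $M\omega+Q(\omega)=\Delta^2\eta$ becomes
\[
\omega'=\operatorname{adj}(M)\bigl(\eta-\Delta^{-2}Q(\Delta\omega')\bigr).
\]
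Its solution is a power series in $\eta$ with regular coefficients. So $h(w+\omega)=\sum\Delta^{2|\alpha|}(D_y^\alpha h)\eta^\alpha$ has regular coefficients, which proves the claim.

Now let $w_1,\dots,w_n$ be \'etale coordinates on an open subset of the smooth locus of $X$. Let $\sigma_i$ and $\sigma$ be the coefficients of the forms $s_i$ and $s$ in these coordinates. Add a variable $w_0$, and put $y_i=w_0\sigma_i$ for $0\leq i\leq n$. Then $\Delta=\pm w_0^n\sigma_0^{n+1}\det(\partial z/\partial w)$. Up to the factor $\pm w_0^n$, this is the coefficient of the form $s_0^{n+1}(dz)^{(n+1)m+1}$.

Apply the claim to $h=w_0^a\sigma=y_0^a\cdot(s/s_0^a)$. We have $D_y^{(0,\alpha)}h=y_0^{a-|\alpha|}D^\alpha(s/s_0^a)$. Setting $w_0=1$, we obtain
\[
s_0^{a+(2n+1)|\alpha|}D^\alpha(s/s_0^a)\in R_{am+|\alpha|((2n+1)m+2)} .
\]
So we may take $\vartheta=s_0^{2n+1}u$ with $0\neq u\in R_{2m-2}$.
\end{proof}

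\subsection{The trace along a centre of high multiplicity}

Let $\KK$ be a finitely generated extension of $k$. Let $(\cO,I)$ be the localization of $\LL\otimes_k\KK$ at a prime ideal. It is a regular local ring of dimension at most $n$, in which the nonzero elements of $\LL$ are units.

The monomials in $z_1,\dots,z_n$ and in a separating transcendence basis of $\KK$, with exponents less than $q$, form a basis of $\cO$ over its subring of $q$-th powers. Let $T:\cO\to\cO$ be the $q^{-1}$-linear map that takes the top coefficient, as $T_q$ does. For every ideal $\mathfrak c$ and every $\ell$,
\begin{equation}\label{fedder}
f\in\mathfrak c^{[q]}\iff T(f\cO)\subset\mathfrak c,\qquad\quad
T(R_{q\ell+1}\otimes\KK)\subset R_{\ell+1}\otimes\KK .
\end{equation}

\begin{definition}
We say that $I$ has {\bf weight at most} $\theta$ if there are positive integers $a,b$ with $a/b\leq\theta$ and a subset $\Lambda\subset(R_a\otimes\KK)\cap I^b$ which generates an $I$-primary ideal.
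\end{definition}

\begin{lemma}\label{socle}
Suppose that $I$ has weight at most $\theta$. Put $N=\lfloor(n+1)\theta\rfloor+2$.
\begin{enumerate}
\item For all large $q$ there is a nonzero $q^{-1}$-linear map $\cO/I\to\cO/I$ which, for every $\ell$, sends the image of $R_{q\ell}\otimes\KK$ into the image of $R_{\ell+N}\otimes\KK$.
\item $I$ is generated by elements of $R_{N+nm}\otimes\KK$.
\item If $\cO/I=\KK$, then $I$ is generated by elements of $R_N\otimes\KK$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose generators of $I$ lying in some $R_{a'}\otimes\KK$, and an integer $r$ with $I^r\subset\Lambda\cO$. Let $I^2\subset\mathfrak c\subset I$ be an ideal. Then $I^{(n+1)q}\subset\mathfrak c^{[q]}$.

Take a longest product of elements of $\Lambda$, possibly empty, which is not in $\mathfrak c^{[q]}$. It has fewer than $(n+1)q/b$ factors. Multiply it by as many generators of $I$ as possible while staying outside $\mathfrak c^{[q]}$. Fewer than $r$ of them are used. The resulting product has degree at most $(n+1)\theta q+ra'$. For large $q$ we can raise its degree and obtain
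\[
\sigma\in R_{q(N-1)+1}\otimes\KK,\qquad \sigma\notin\mathfrak c^{[q]},\qquad \sigma I\subset\mathfrak c^{[q]} .
\]
By (\ref{fedder}), $T(\sigma I)\subset\mathfrak c$ and $T(\sigma\cO)\not\subset\mathfrak c$. For $\mathfrak c=I$, the map $T(\sigma\,\cdot\,)$ induces the map in (1).

Next suppose that $I/\mathfrak c$ has length one. Since $I\cdot T(\sigma\cO)=T(\sigma I^{[q]})\subset\mathfrak c$, no element of $T(\sigma\cO)$ is a unit. So $T(\sigma\cO)\subset I$. Over its $q$-th powers, $\cO$ is generated by the elements $s_0^{nq}z^\beta\otimes y$ with $0\leq\beta_i<q$ and $y\in\KK$, and these lie in $R_{nmq}\otimes\KK$. Hence $R_{N+nm}\otimes\KK$ contains an element of $I\setminus\mathfrak c$. As this holds for every such $\mathfrak c$, we get (2).

In case (3) we have $\cO=\KK+I$. So already $T(\sigma y)\notin\mathfrak c$ for some $y\in\KK$, and $T(\sigma y)\in R_N\otimes\KK$.
\end{proof}

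\subsection{A subadjunction inequality}\label{subsec:sub}

Let $k\subset\KK\subset\LL$ be a subfield which is algebraically closed in $\LL$. Suppose that $W$ is a regular projective $\KK$-variety of dimension $d\geq1$ with function field $\LL$. Let $H$ be a very ample divisor on $W$. We write $H^0(B)\subset\LL$ for the sections of a divisor $B$ on $W$. Dimensions and intersection numbers are taken over $\KK$. We do not assume that $W$ is geometrically reduced.

The local rings of $W$ are local rings of a smooth $k$-variety birational to $X$. Let $K_W$ be the divisor of $dz$ on $W$. Since $X$ has canonical singularities,
\[
\bar R_a:=\KK R_a\subset H^0(aK_W).
\]
In particular $K_W$ is big.

For $u\in\LL^*$, let $\mathfrak t_u$ be the smallest fractional ideal on $W$ with $u\in\mathfrak t_u^{[q]}$ (cf.\ \cite{BMS}). Locally it is generated by the coefficients of $u$ in the monomial basis given by \'etale coordinates. Its order along a prime divisor $E$ is $\lfloor\ord_E(u)/q\rfloor$.

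\begin{lemma}\label{gg}
Let $B$ be a divisor with $B-dH$ ample. For all large $q$ and all $u\in\LL^*$, the finite-dimensional $\KK$-space $T_q\bigl(uH^0(K_W+qB)\bigr)$ generates the sheaf $\mathfrak t_u\cdot\cO_W(K_W+B)$.
\end{lemma}
\begin{proof}
Let $\mathrm{Fr}$ be the absolute Frobenius of $W$, which is finite. By Serre vanishing, $H^i(W,K_W+q(B-iH))=0$ for $1\leq i\leq d$ and large $q$. So $\mathrm{Fr}^e_*\cO_W(K_W+qB)$ is $0$-regular with respect to $H$, hence globally generated.

The map $f\mapsto T_q(uf)$ is $\cO_W$-linear on this sheaf. Let $w$ be \'etale coordinates, write $dz=h\,dw$, and let $b$ be a local equation of $B$. If $T_q^w$ is the trace in the coordinates $w$, then $T_q(f)=h^{-1}T^w_q(hf)$. So the image is locally $h^{-1}b^{-1}T^w_q(u\cO_W)=h^{-1}b^{-1}\mathfrak t_u$.
\end{proof}

For a nonzero finite-dimensional $\KK$-subspace $U\subset\LL$, we define the {\bf cost} of $U$ by
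\[
\kappa(U)=\inf\{a/\ell:\ \phi\,U^\ell\subset\bar R_a\text{ for some }\phi\in\LL^*\}.
\]
It is finite, increases with $U$, and is unchanged when $U$ is multiplied by an element of $\LL^*$. Also $\kappa(UU')\leq\kappa(U)+\kappa(U')$ and $\kappa(U^\ell)=\ell\kappa(U)$.

\begin{lemma}\label{cost}
Let $U,U'$ be nonzero finite-dimensional $\KK$-subspaces of $\LL$.
\begin{enumerate}
\item If $U'$ is contained in the sheaf $\cO_WU$, then $\kappa(U')\leq\kappa(U)$.
\item If $a>\kappa(U)$ is an integer, then for all large $\ell$ there is $h\in\LL^*$ with $hU'U^\ell\subset\bar R_{\ell a}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $V=U+U'$. Every valuation of $\LL/\KK$ has a centre on $W$, so it takes the same minimum on $U$ and on $V$. Hence $U$ has no base point on $\operatorname{Proj}\bigoplus V^j$, and $\bigoplus V^j$ is a finite module over $\bigoplus U^j$. So there is $j$ with $V^\ell=U^{\ell-j}V^j$ for all $\ell\geq j$. Thus $\ell\kappa(U')\leq(\ell-j)\kappa(U)+j\kappa(V)$. Let $\ell\to\infty$.

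(2) Choose $\phi U^r\subset\bar R_{a'}$ with $a'<ra$. Choose $a''$ and $\phi_i$ with $\phi_iU'U^i\subset\bar R_{a''}$ for $0\leq i<r$. If $\ell=rj+i$, then $\phi^j\phi_iU'U^\ell\subset\bar R_{ja'+a''}$. For large $\ell$ the degree can be raised to $\ell a$.
\end{proof}

\begin{theorem}\label{subadj}
Suppose that for all large $q$ there is a nonzero $q^{-1}$-linear map $\psi:\LL\to\LL$ with $\psi(\bar R_{q\ell})\subset\bar R_{\ell+N}$ for all $\ell\geq1$. If $j,r\geq0$ and $H^0(jK_W+rH)\neq0$, then
\[
\kappa\bigl(H^0(jK_W+rH)\bigr)\leq j(N+1)+r\,\kappa\bigl(H^0(H)\bigr).
\]
\end{theorem}
\begin{proof}
Let $B$ be a divisor such that $B$ and $K_W+B$ are globally generated and $B-dH$ is ample. We first show that, for every $U$,
\begin{equation}\label{step}
\kappa\bigl(H^0(K_W+B)\,U\bigr)\leq\kappa\bigl(H^0(B)\,U\bigr)+N+1 .
\end{equation}
Put $a=\lfloor\kappa(H^0(B)U)\rfloor+1$. There is $j_0$ such that $H^0(K_W+qB)=H^0(K_W+j_0B)H^0(B)^{q-j_0}$ for $q\geq j_0$. So by Lemma \ref{cost}(2), for large $q$ there is $h\in\LL^*$ with
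\[
h\,H^0(K_W+qB)\,U^q\subset\bar R_{qa}.
\]
Write $\psi=T_q(g\,\cdot\,)$ and put $U'=T_q\bigl(gh\,H^0(K_W+qB)\bigr)$. Since $\psi(fu^q)=u\psi(f)$ for $u\in U$, we get $U'U\subset\bar R_{a+N}$.

By Lemma \ref{gg}, $U'$ generates $\mathfrak t_{gh}\cO_W(K_W+B)$. Since $gh\in\mathfrak t_{gh}^{[q]}\subset\mathfrak t_{gh}^q$, it follows that
\[
gh\,\bigl(H^0(K_W+B)\,U\bigr)^q\subset\cO_W\,(U'U)^q .
\]
Lemma \ref{cost}(1) now gives $\kappa(H^0(K_W+B)U)\leq a+N$. This proves (\ref{step}).

Put $V=H^0(jK_W+rH)$. Choose a positive multiple $A$ of $H$ such that, for $0\leq i\leq j$, the divisor $B_i=A+rH+iK_W$ is globally generated and $B_i-dH$ is ample. We have $H^0(A)V\subset H^0(B_j)$ and $H^0(B_0)\subset\cO_WH^0(A)H^0(H)^r$. Applying (\ref{step}) $j$ times, we obtain for every $U$
\[
\kappa\bigl(H^0(A)\,V\,U\bigr)\leq\kappa\bigl(H^0(A)\,U\bigr)+\gamma,\qquad \gamma:=j(N+1)+r\kappa\bigl(H^0(H)\bigr).
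\]
Taking $U=\KK,V,V^2,\dots$ in turn gives $\ell\kappa(V)\leq\kappa(H^0(A))+\ell\gamma$ for every $\ell$. Hence $\kappa(V)\leq\gamma$.
\end{proof}

\subsection{Positivity of the canonical divisor}

We keep the notation of Section \ref{subsec:sub}. Let $\rho(W)$ be the rank of the group of divisors on $W$ modulo numerical equivalence. The next theorem takes the place of deformation invariance of the volume.

\begin{theorem}\label{pigeon}
There are divisors $G_j\leq(j+1)K_W+(d+1)H$, $j\geq1$, with the following properties.
\begin{enumerate}
\item $|G_j|$ is nonempty and has no fixed component.
\item No two of the $G_j$ are numerically equivalent.
\item For every $C$, the number of $j$ with $G_j\cdot H^{d-1}\leq C$ is bounded in terms of $C$, $H^d$ and $\rho(W)$.
\end{enumerate}
\end{theorem}
\begin{proof}
For a prime divisor $E$, put
\[
\gamma_E=\lim_{\ell\to\infty}\frac1\ell\min\{\mult_ED:D\in|\ell K_W|\}.
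\]
By subadditivity the limit exists and is an infimum. So $\Gamma=\sum\gamma_EE$ is a finite sum, and $D\geq\Gamma$ for every effective $D\sim_{\mathbb Q}K_W$. This is the negative part of Nakayama \cite{Na}. Define
\[
G_j=(j+1)K_W+(d+1)H-\lfloor j\Gamma\rfloor .
\]

(1) Fix $E$. For large $q$ there is $u\in H^0(qjK_W)$ whose divisor $D\in|qjK_W|$ satisfies $\lfloor\mult_E(D)/q\rfloor=\lfloor j\gamma_E\rfloor$. Apply Lemma \ref{gg} with $B=(d+1)H$. In codimension one, the sheaf generated there is
\[
\cO_W\bigl((j+1)K_W+B-\lfloor D/q\rfloor\bigr).
\]
It is contained in $\cO_W(G_j)$, because $D/q\geq j\Gamma$. The two sheaves agree at the generic point of $E$. So $E$ is not a fixed component of $|G_j|$.

(2) Suppose that $G_j\equiv G_{j'}$ with $j<j'$. Then
\[
(j'-j)K_W\equiv\Gamma':=\lfloor j'\Gamma\rfloor-\lfloor j\Gamma\rfloor .
\]
So $\Gamma'$ is big. It is also effective, and $\varepsilon\Gamma'\leq\Gamma$ for some rational $\varepsilon>0$. By bigness there is an effective $\Gamma''\sim_{\mathbb Q}\Gamma'$ different from $\Gamma'$. As the two have the same degree, some $E$ has $\mult_E\Gamma''<\mult_E\Gamma'$.

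For every effective $D\sim_{\mathbb Q}K_W$, the divisor $D+\varepsilon(\Gamma''-\Gamma')\sim_{\mathbb Q}K_W$ is again effective. Its multiplicity along $E$ is smaller than that of $D$ by a fixed positive amount. This contradicts the definition of $\gamma_E$.

(3) For $d=1$ this follows from (2). Let $d\geq2$ and $h=H^d$. The variety $W$ is geometrically irreducible. By the Hodge index theorem \cite[Exp.\ XIII]{SGA}, the integral form $Q(v)=-v^2\cdot H^{d-2}$ is positive definite on the lattice of numerical classes with $v\cdot H^{d-1}=0$.

Put $v_j=hG_j-(G_j\cdot H^{d-1})H$. By (1) we have $G_j^2\cdot H^{d-2}\geq0$. So $Q(v_j)\leq hC^2$ whenever $G_j\cdot H^{d-1}\leq C$. Distinct lattice points are at distance at least one. Hence there are at most $(2C\sqrt h+1)^{\rho(W)}$ possible $v_j$ and at most $C+1$ possible degrees. These two data determine the class of $G_j$, so (2) gives the bound.
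\end{proof}

\subsection{Regular models of bounded degree}

\begin{lemma}\label{models}
Fix $n$, $d$ and $D$. For each $i\geq1$ let $\KK_i$ be a finitely generated field of transcendence degree $n-d$ over an algebraically closed field of characteristic $p_i>0$. Let $\LL_i=\KK_i(z_1,\dots,z_{n+1})$. Suppose that $z_1,\dots,z_d$ is a transcendence basis of $\LL_i/\KK_i$, and that for $j>d$ the elements $z_1,\dots,z_d,z_j$ satisfy a nonzero polynomial relation of degree at most $D$ over $\KK_i$. Assume either that $p_i\to\infty$, or that all $p_i$ equal $p$ and {\rm Res}$(n,p)$ holds.

Then there is $D'$ such that, for infinitely many $i$, the field $\LL_i$ has a regular projective model $W_i\subset\mathbb P^M_{\KK_i}$ with the following properties. Its degree and $\rho(W_i)$ are at most $D'$, and its homogeneous coordinates are polynomials in the $z_j$ of degree at most $D'$.
\end{lemma}
\begin{proof}
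Fix a nonprincipal ultrafilter; ``almost all $i$'' refers to it. Let $\KK^*\subset\LL^*$ here denote the ultraproducts, and let $z_j^*\in\LL^*$ be the limits of the $z_j$. The relations have bounded degree, so $F^*=\Spec\KK^*[z^*]$ has dimension $d$.

In the first case $\KK^*$ has characteristic zero. In the second case it has a finite $p$-basis, namely the limit of $p$-bases of the $\KK_i$. By Hironaka's theorem \cite{Hi} or by Res$(n,p)$, the variety $F^*$ is birational to a regular projective variety $W^*\subset\mathbb P^M_{\KK^*}$. The birational map is given by polynomials in $z^*$.

Define $F^*$, $W^*$ and this map over a finitely generated subring $A\subset\KK^*$. After localizing $A$, both schemes are flat over $A$ with fibres of pure dimension $d$, and the map is an isomorphism between fibrewise dense open subsets. The inclusion $A\subset\KK^*$ is the limit of homomorphisms $A\to\KK_i$, defined for almost all $i$. Let $F_i'$ and $W_i'$ be the corresponding fibres.

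We claim that $W_i'$ is regular for almost all $i$. By the Jacobian criterion \cite[\S30]{Ma}, the regularity of $W^*$ says that a certain matrix has rank $M-d$ at every point of each affine chart. This matrix consists of the derivatives of the equations with respect to the coordinates and, in characteristic $p$, with respect to the $p$-basis. By the Nullstellensatz the rank condition amounts to finitely many polynomial identities. They hold over $\KK_i$ for almost all $i$, and the same criterion proves the claim.

For almost all $i$, the point $z$ is an $\LL_i$-point of $F_i'$. It has transcendence degree $d$, so it lies over a generic point of $F_i'$. Hence $\LL_i$ is the function field of a connected component $W_i$ of $W_i'$.

The degree of $W_i'$ and the degrees of the coordinate polynomials are independent of $i$. Finally, $\rho(W_i)$ is at most the second \'etale Betti number of the geometric fibre. That number is bounded over $\Spec A$, by proper base change and constructibility.
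\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{three}}

\subsection{A filtration by base loci}

Choose an affine open subset $X^\circ$ of the smooth locus of $X$ on which $z_1,\dots,z_n$ are \'etale coordinates and $s_0$, $\vartheta$ are units. Then $R_a\subset\cO(X^\circ)$. Consider
\[
X^\circ_\LL=\Spec\bigl(\cO(X^\circ)\otimes_k\LL\bigr),
\]
where the second factor is the field of scalars. Let $\delta$ be its $\LL$-rational point given by the diagonal. For any point $\xi$ of this regular scheme, $\ord_\xi$ denotes the order in the local ring at $\xi$.

For an integer $t\geq1$, let $B_t\subset X^\circ_\LL$ be the common zero set of the spaces
\[
\Lambda_{t,a}=\{s\in S_a\otimes\LL:\ \ord_\delta s\geq ta\},\qquad a\geq1 .
\]
For sufficiently divisible $a$, the single space $\Lambda_{t,a}$ cuts out $B_t$. We obtain a filtration
\[
\delta\in B_1\subset B_2\subset B_3\subset\cdots,
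\]
and we put $d(t)=\dim_\delta B_t$.

\begin{lemma}\label{diff}
Let $\xi\in B_t$, $s\in S_a\otimes\LL$, and let $b\geq1$ be an integer. If $\ord_\delta s\geq ta+(ct+1)b$, then $\ord_\xi s\geq b$.
\end{lemma}
\begin{proof}
The local rings of $X^\circ_\LL$ are local rings of the smooth $k$-variety $X^\circ\times X^\circ$, whose Hasse derivatives are the $D^\alpha\otimes D^\beta$. Since $k$ is perfect, the Zariski--Nagata theorem applies: a function has order at least $b$ at $\xi$ if and only if all its derivatives with $|\alpha|+|\beta|<b$ vanish at $\xi$.

For such $\alpha,\beta$, the section $(\partial^\alpha\otimes D^\beta)s$ lies in $S_{a+c|\alpha|}\otimes\LL$ by Lemma \ref{deriv}. It is a unit multiple of $(D^\alpha\otimes D^\beta)(s/s_0^a)$. Its order at $\delta$ is at least $ta+ctb\geq t(a+c|\alpha|)$. So it vanishes on $B_t$.
\end{proof}

\begin{lemma}\label{nontriv}
If $m_0>4$, then $d(t)\geq1$ for $t\geq2(n+1)(n+3)$.
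\end{lemma}
\begin{proof}
Suppose that $\delta$ is isolated in $B_t$. Then its maximal ideal $I$ has weight at most $m/t$. By Lemma \ref{socle}(3), $I$ is generated by elements of $R_N\otimes\LL$. Since $m\leq(n+3)m_0$, we have
\[
N\leq(n+1)m/t+2\leq m_0/2+2<m_0 .
\]
Now $I/I^2=\Omega_{\LL/k}$, so the differentials of the ratios of elements of $R_N$ span $\Omega_{\LL/k}$. This contradicts the minimality of $m_0$.
\end{proof}

When the filtration has a gap, it defines a fibration of $X$.

\begin{lemma}\label{fib}
Suppose that $d(t)=d(t')=d$, where $t'\geq t+(ct+1)t$. Then exactly one irreducible component $Z$ of $B_t$ contains $\delta$, and $Z$ is also a component of $B_{t'}$.

Moreover there is a subfield $k\subset\KK\subset\LL$, algebraically closed in $\LL$, with $\operatorname{trdeg}\LL/\KK=d$ and the following property. If $F\subset X^\circ_\KK$ is the closure of the image of $\delta$, then $F$ has function field $\LL$ and $Z=(F_\LL)_{\rm red}$.
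\end{lemma}
\begin{proof}
Let $\Omega$ be an algebraically closed field of infinite transcendence degree over $k$. Call $x\in X^\circ(\Omega)$ generic if it lies over the generic point of $X$. Such a point gives an embedding $\LL\cong k(x)\subset\Omega$. Let $B_t(x)\subset X^\circ_\Omega$ be the corresponding base change of $B_t$. It is the common zero set of the sections $s\in S_a\otimes\Omega$ with $\ord_xs\geq ta$, and these sections are spanned by $\Lambda_{t,a}$.

Let $x,y$ be generic with $y\in B_t(x)$. By Lemma \ref{diff}, if $s\in S_a\otimes\Omega$ and $\ord_xs\geq t'a$, then $\ord_ys\geq ta$. Therefore
\begin{equation}\label{triangle}
B_t(y)\subset B_{t'}(x).
\end{equation}

Fix a generic $x$. Let $V$ be a $d$-dimensional component of $B_t(x)$ through $x$. Since $d(t')=d$, it is also a component of $B_{t'}(x)$. Let $y\in V(\Omega)$ be a generic point of $V$ over $\overline{k(x)}$. It specializes to $x$, so it is generic on $X$.

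Near $y$ the set $B_{t'}(x)$ coincides with $V$. As $\dim_yB_t(y)=d$, the inclusion (\ref{triangle}) shows that $V$ is the only component of $B_t(y)$ through $y$. An automorphism of $\Omega/k$ takes $y$ to $x$. So $B_t(x)$ also has only one component through $x$, and this is $V$. The first assertion follows.

Let $\KK'\supset k$ be the field of definition of $V$. By uniqueness, $V$ is stable under $\operatorname{Aut}(\Omega/k(x))$ and under $\operatorname{Aut}(\Omega/k(y))$. So $\KK'$ lies in the perfect closures of both $k(x)$ and $k(y)$. The first inclusion gives $\operatorname{trdeg}\KK'(y)/\KK'=d$. The second gives $\operatorname{trdeg}\KK'(y)/k=n$. Hence $\KK'$ has transcendence degree $n-d$ over $k$.

Let $\KK$ consist of the elements of $\LL=k(x)$ which are algebraic over $\KK'$. Then $\KK'$ lies in the perfect closure of $\KK$, and $\operatorname{trdeg}\LL/\KK=d$. The variety $F$ is geometrically irreducible of dimension $d$, because $\KK$ is algebraically closed in $\LL$. The support of $F_\Omega$ is the closure of $x$ over $\overline\KK$. It is contained in $V$, so it equals $V$.
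\end{proof}

\subsection{The degree of the generic fibre}

In this subsection we assume that
\begin{equation}\label{gap}
d(t)=d(t')=d\geq1,\qquad t'=t+(ct+1)\lambda,
\end{equation}
where $\lambda\geq t$ is an integer. Let $Z$, $\KK$, $F$ be as in Lemma \ref{fib}. Let $(\cO_Z,I_Z)$ be the local ring of $X^\circ_\LL$ at the generic point of $Z$.

The scheme $F_\LL$ may be nonreduced, so we estimate $Z$ first and $F$ afterwards. Let $(\KK_0,Y)$ be either $(\LL,Z)$ or $(\KK,F)$. Let $(\cO,I)$ be the local ring of $X^\circ_{\KK_0}$ at the generic point of $Y$. It is a localization of $\LL\otimes_k\KK_0$ of dimension $n-d$.

\begin{lemma}\label{count}
Suppose that $I_Z^\mu\subset I\cO_Z$ with $1\leq\mu\leq\lambda$. Then $I$ has weight at most $m\mu/\lambda$. Moreover, for every $a\geq1$, the image of $S_a\otimes\KK_0$ in $\cO/I$ has dimension at most $Ca^d$ over $\KK_0$, where $C$ depends only on $n$, $t$ and $\mu$.
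\end{lemma}
\begin{proof}
The scheme $Y\times_{\KK_0}\LL$ is irreducible. It has no embedded points, being obtained from an integral scheme by a field extension. So $(\cO/I^b)\otimes_{\KK_0}\LL$ injects into $\cO_Z/I^b\cO_Z$. Consequently, for $s\in\cO\otimes_{\KK_0}\LL$,
\begin{equation}\label{descend}
\ord_Zs\geq\mu b\ \Longrightarrow\ s\in I^b\otimes_{\KK_0}\LL .
\end{equation}

Take $a$ sufficiently divisible. The space $\Lambda_{t',a}$ generates an $I_Z$-primary ideal, because $Z$ is a component of $B_{t'}$. By Lemma \ref{diff} it is contained in $I_Z^{\lambda a}$. Expand its elements in a basis of $\LL$ over $\KK_0$, and let $\Lambda\subset S_a\otimes\KK_0$ be the set of coefficients. By (\ref{descend}), $\Lambda\subset I^{\lambda a/\mu}$. Since $\cO\to\cO_Z$ is faithfully flat, $\Lambda$ generates an $I$-primary ideal. This proves the first assertion.

In particular $I$ has weight at most $m$. By Lemma \ref{socle}(2), it is generated by sections of degree at most $(2n+1)m+2$. Raising the degree, we find a regular system of parameters
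\[
\gamma_1,\dots,\gamma_r\in S_c\otimes\KK_0,\qquad r=n-d .
\]

Now let $a\geq1$ be arbitrary. Let $u_1,\dots,u_h\in S_a\otimes\KK_0$ have linearly independent images in $\cO/I$. The sections
\[
s_0^{c(a-|\alpha|)}\gamma^\alpha u_j\in S_{(c+1)a}\otimes\KK_0,\qquad |\alpha|\leq a,\quad 1\leq j\leq h,
\]
are linearly independent modulo $I^{a+1}$, since $\operatorname{gr}_I\cO$ is a polynomial ring in the $\gamma_i$. By (\ref{descend}), every nontrivial $\LL$-linear combination of them has order less than $\mu(a+1)$ along $Z$. By Lemma \ref{diff}, its order at $\delta$ is less than
\[
M=t(c+1)a+(ct+1)\mu(a+1).
\]
Counting jets at $\delta$, we get $\binom{a+r}{r}h\leq\binom{M+n}{n}$. Hence $h\leq Ca^d$.
\end{proof}

\begin{theorem}\label{fibre}
There are integers $\mu$, $D$ and $C$, depending only on $n$ and $t$, such that the following holds whenever {\rm(\ref{gap})} is satisfied with $\lambda\geq\max(t,\mu)$. Put $\bar R_a=\KK R_a$.
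\begin{enumerate}
\item After renumbering, $z_1,\dots,z_d$ is a transcendence basis of $\LL/\KK$. For $d<j\leq n+1$, the elements $z_1,\dots,z_d,z_j$ satisfy a nonzero relation of degree at most $D$ over $\KK$.
\item $\dim_\KK\bar R_{am}\leq Ca^d$ for every $a\geq1$.
\item The hypothesis of Theorem \ref{subadj} on the maps $\psi$ holds for some $N\leq(n+1)\mu m/\lambda+2$.
\end{enumerate}
\end{theorem}
\begin{proof}
The map $X^\circ\to\mathbb A^n$ is quasi-finite. So we may assume that $z_1,\dots,z_d$ are algebraically independent on $Z$, and hence on $F$.

Apply Lemma \ref{count} to $(\LL,Z)$ with $\mu=1$, and let $C_1$ be the constant obtained. Choose $D$ with $\binom{D+d+1}{d+1}>C_1D^d$ for all $d\leq n$. The monomials of degree at most $D$ in $z_1,\dots,z_d,z_j$, multiplied by $s_0^D$, lie in $S_D$. They are therefore linearly dependent on $Z$. So for each $j>d$, some irreducible polynomial $P_j$ over $\LL$ of degree at most $D$ in these $d+1$ functions vanishes on $Z$. It involves $z_j$. We normalize one of its coefficients to be $1$.

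Over $\overline\LL$, the zero set of $P_j$ is the closure of the image of $F_{\overline\LL}$ in $\mathbb A^{d+1}$. This is an irreducible hypersurface defined over $\overline\KK$. So $P_j$ is a constant multiple of a power of a polynomial over $\overline\KK$. By the normalization, its coefficients lie in $\LL\cap\overline\KK=\KK$. Thus $P_j$ vanishes on $F$, which proves (1).

The ring $\cO_Z$ is essentially \'etale over a localization of the polynomial ring in $z_{d+1},\dots,z_n$ over the field of rational functions in $z_1,\dots,z_d$ with coefficients in $\LL$. Hence $\cO_Z/(P_{d+1},\dots,P_n)$ has length at most $\mu:=D^n$. These $P_j$ lie in the ideal $I$ of $F$, so $I_Z^\mu\subset I\cO_Z$.

We may now apply Lemma \ref{count} to $(\KK,F)$. Here $\cO/I=\LL$, and the image of $R_a\otimes\KK$ is $\bar R_a$. This gives (2). Combined with Lemma \ref{socle}(1), it also gives (3).
\end{proof}

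\subsection{Application of the subadjunction inequality}

Let $X_i$ be a sequence of $n$-folds of general type in characteristics $p_i>0$. Assume either that $p_i\to\infty$, or that all $p_i$ equal $p$ and Res$(n,p)$ holds. Let $m_i$ be the integer attached to $X_i$ in Lemma \ref{bir}. We show that $m_i$ cannot tend to infinity.

Suppose that it does. Let $d_i(t)$ be the function of Section 3.1 for $X_i$. Passing to a diagonal subsequence, we may assume that for each $t$ the value $d_i(t)$ is independent of $i$ for large $i$. The limit function is nondecreasing and at most $n$. So it has a constant value $d$ from some $t$ on, and $d\geq1$ by Lemma \ref{nontriv}. We fix this $t$. Then (\ref{gap}) holds for $X_i$, for all large $i$, with integers $\lambda_i\to\infty$.

Theorem \ref{fibre} gives subfields $\KK_i$, constants $C$ and $D$ independent of $i$, and integers $N_i$ with
\begin{equation}\label{small}
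\frac{m_i}{N_i+1}\longrightarrow\infty .
\end{equation}
By Lemma \ref{models}, after passing to a further subsequence, we have regular projective models $W_i$ over $\KK_i$ with a constant $D'$ independent of $i$.

We now drop the index $i$. Let $H$ be the hyperplane class of $W$. The homogeneous coordinates of $W$ generate $\cO_W(H)$, and their products with $s_0^{D'}$ lie in $\bar R_{D'm}$. By Lemma \ref{cost}(1),
\[
\kappa\bigl(H^0(H)\bigr)\leq D'm .
\]

Let $G_j$ be the divisors of Theorem \ref{pigeon}, and consider any $j$ with $(j+1)(N+1)\leq m$. Put
\[
U=H^0(G_j)\,H^0(H)\subset H^0\bigl((j+1)K_W+(d+2)H\bigr).
\]
By Theorem \ref{subadj},
\[
\kappa(U)\leq(j+1)(N+1)+(d+2)D'm<bm,\qquad b:=(n+2)D'+2 .
\]
By Lemma \ref{cost}(2) and Theorem \ref{fibre}(2), for all large $\ell$ we have
\[
\dim U^\ell\leq\dim\bar R_{\ell bm}\leq C(b\ell)^d .
\]

Let $M$ be the free part of $|G_j|$ on the normalized blow-up of its base ideal. Since $|G_j|$ has no fixed component, $M\cdot H^{d-1}=G_j\cdot H^{d-1}$. The system $U$ defines a birational morphism on this blow-up, under which the hyperplane class pulls back to $M+H$. Therefore
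\[
d\,G_j\cdot H^{d-1}\leq(M+H)^d=\lim_{\ell\to\infty}\frac{d!\,\dim U^\ell}{\ell^d}\leq d!\,C\,b^d .
\]
The right side, $H^d$ and $\rho(W)$ are bounded independently of $i$. By Theorem \ref{pigeon}(3), so is the number of $j$ with $(j+1)(N+1)\leq m$. This contradicts (\ref{small}).

\medskip
If Theorem \ref{main} were false, Lemma \ref{bir} would give a sequence with $p_i\to\infty$ and $m_i\to\infty$. We have just excluded this, so Theorem \ref{main} is proved. $\square$

\medskip
In the same way, $m$ is bounded in any fixed characteristic $p$ for which Res$(n,p)$ holds. For $n=3$ we take the maximum of $\nu_3$, the bounds for the finitely many primes $p\leq p_3$, and the bound in characteristic zero. This proves Theorem \ref{three}. $\square$

\section{Varieties of bounded volume}

Theorem \ref{main} allows one to transfer the structure theory of complex varieties of general type to large characteristic.

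\begin{theorem}\label{bounded}
For every $n$ and $v>0$ there are integers $b$ and $p'$ with the following property. Let $X$ be an $n$-fold of general type in characteristic $p>p'$ with $\vol(X)\leq v$. Then:
\begin{enumerate}
\item $X$ is birational to a smooth projective variety;
\item the canonical ring of $X$ is finitely generated, and on its Proj $Y$ the divisor $bK_Y$ is Cartier and very ample;
\item $\vol(X)$ is the volume of a complex $n$-fold of general type.
\end{enumerate}
\end{theorem}
\begin{proof}
Otherwise there are varieties $X_i$ over fields $k_i$ of characteristic $p_i>\max(i,p_n)$ which violate the conclusion for $b=i!$. (Here $p_n$ is the constant of Theorem \ref{main}.) By that theorem, $|\nu_nK_{X_i}|$ is birational. Its image has degree at most $\nu_n^nv$, so a general projection shows that $X_i$ is birational to a hypersurface of bounded degree.

We apply the proof of Lemma \ref{models} with $\KK_i=k_i$ and $d=n$. It gives a smooth projective variety $W^*$ over the ultraproduct $k^*$, which is algebraically closed of characteristic zero. It also gives a model of $W^*$ over a finitely generated ring $A\subset k^*$ whose fibres $W_i$ over $k_i$ are smooth and birational to $X_i$. We may enlarge and localize $A$ freely. Hence any property which holds over a nonempty open subset of $\Spec A$ holds for almost all $W_i$.

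The varieties $W_i$ and $X_i$ have the same canonical ring, so $|\nu_nK_{W_i}|$ is birational. Over an open subset of $\Spec A$, the formation of $H^0(\nu_nK)$ commutes with base change and the dimension of the image of the associated map is constant. Thus $W^*$ is of general type.

By \cite{BCHM} and \cite{Hi}, we may choose $W^*$ with a birational morphism $\pi:W^*\to Y^*$ onto a normal projective variety such that
\[
b_0K_{W^*}\sim\pi^*H+E .
\]
Here $b_0$ is a positive integer, $H$ is very ample, and $E$ is effective and exceptional. These data spread out over $A$. So for almost all $i$ we have
\[
H^0(W_i,\ell b_0K_{W_i})=H^0(Y_i,\ell H)\quad\text{for all }\ell,
\]
with $Y_i$ normal and $b_0K_{Y_i}\sim H$ very ample. Hence the canonical ring of $X_i$ is finitely generated with Proj equal to $Y_i$, and $\vol(X_i)=H^n/b_0^n=\vol(W^*)$. The fraction field of $A$ embeds in $\mathbb C$, so this is the volume of a complex $n$-fold. Since $b_0$ divides $i!$ for large $i$, we have a contradiction.
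\end{proof}

\noindent{\bf Proof of Theorem \ref{volume}.} By Theorem \ref{bounded}, every volume $\leq v$ in characteristic $p>p'$ lies in $b^{-n}\mathbb Z$ and occurs over $\mathbb C$. Conversely, spreading out a canonical model as above shows that the volume of any given complex $n$-fold of general type occurs in every sufficiently large characteristic. So the complex volumes $\leq v$ also lie in $b^{-n}\mathbb Z$ and are finite in number. Hence they all occur once $p$ is large enough. The last assertion follows by taking $v$ larger than the least complex volume. $\square$

\end{document}
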